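\documentclass{amsbook}
\usepackage{amssymb}
\title{Exponential Gonality of Dynatomic Curves\\ in Every Bifurcating Family}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem*{ulemma}{Lemma}
\newtheorem*{utheorem}{Theorem}
\newtheorem*{ucorollary}{Corollary}
\newtheorem*{mainone}{Main Theorem (first version)}
\newtheorem*{maintwo}{Main Theorem (second version, number field case)}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^{1}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\frontmatter
\begin{abstract}
We consider any one-parameter algebraic family of complex rational maps which is neither isotrivial nor a flexible Latt\`es family. We show that an irreducible curve of preperiodic points, with forward orbits of $N$ elements, has gonality and degree exponential in $N$, and genus comparable to $N$ times its degree. No irreducibility or transversality is assumed. It follows that, over a function field, the lengths of preperiodic orbits in the family are at most a constant times the logarithm of the gonality. This is the correct order of magnitude.
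\end{abstract}
\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}\label{1}

The subject of this paper is the geometry of the curves traced out by preperiodic points as a rational map varies. Let $f_{t}$ be a family of rational maps of degree $d\geq 2$, parametrised by an algebraic curve $B$. Examples to keep in mind are $z^{d}+t$, and the family
$$V_{3}:\quad f_{t}(z)=\frac{(z-t)(z-1)}{z^{2}}.$$
A {\em dynatomic curve} is an irreducible component of one of the curves $f_{t}^{l+n}(z)=f_{t}^{l}(z)$. Its {\em gonality} is the least degree of a nonconstant meromorphic function on its compact model. Write $N$ for the sum of the exact preperiod and the exact period of its generic point. We shall prove that the logarithm of the gonality lies between two positive multiples of $N$, for all large $N$, unless the family is isotrivial or consists of flexible Latt\`es maps.

Dynatomic curves are the dynamical counterparts of modular curves, and their gonality controls their points of small degree. For modular curves, the order of growth of the gonality was found by Abramovich \cite{Ab}. For $z^{d}+t$, Doyle and Poonen \cite{DP} showed that the gonality tends to infinity. Their lower bound is linear in the period, and they point out that the best upper bound is exponential. That the gonality tends to infinity in every non-isotrivial family is the one-dimensional case of Conjecture 10.13(c) of \cite{Tr}. This was recently proved by Ji and Xie \cite{JX}, who also showed that genus divided by degree tends to infinity, outside the Latt\`es case. Their theorems give no rate. We determine the order of growth of $\log({\rm gonality})$, of $\log({\rm degree})$, and of genus divided by degree. Each is of order $N$.

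The main difficulty with a general family is that its dynatomic curves are not known. The curve of all points of period $n$ can be reducible, and there is no evident reason why it should not have a component of small degree. So the proof has to apply to a component about which nothing is given in advance.

The way round this comes from Rees's work on $V_{3}$ \cite{R2}, which is based on her {\em Resident's View} \cite{R1}. There, a path in parameter space is regarded as a path of the free critical value in the dynamical plane of one base map. Two features of this view are important for us. The first is that the fundamental group of a punctured parameter space acts on the circle at infinity of a punctured dynamical plane, with the critical value as base point. We apply the Milnor--Wood inequality to such an action, and find that the degree of a dynatomic curve is exponential in $N$. The second is that the effect of a loop of the critical value can be pulled back, and read as a rewriting of symbolic words. We design four loops whose rewriting rules generate a family of expanders. These force the gonality to be at least a fixed power of the degree. We construct what we need directly, and no theorem of \cite{R1,R2} is assumed.

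Several other ideas are borrowed. The combination of arithmetic equidistribution with bifurcation, in the study of gonality, is due to Ji and Xie \cite{JX}. Our energy estimates follow Baker \cite{B1} and Favre and Rivera-Letelier \cite{FRL}; see also \cite{GV}. The Milnor--Wood inequality \cite{W} is a known tool for bounding sections of surface fibrations \cite{BKM}, and the inequality it gives in \ref{3.1} is a relative of Yamanoi's second main theorem \cite{Y}. Automorphisms of the shift were obtained from loops in parameter space by Blanchard, Devaney and Keen \cite{BDK}, and the rescaling in \ref{4.2} is of the kind used in \cite{Mc2}. The Fourier argument for expansion goes back to Margulis \cite{Mar}, with a version for polynomial rings in \cite{Sh}. The passage from a spectral gap to gonality comes from \cite{LY,Ab,EHK}.

The paper is arranged as follows. Chapter \ref{2} collects known facts, and ends with a first statement of the main theorem. In Chapter \ref{3} we prove the statements about degree and genus. In Chapter \ref{4} we construct the four loops. In Chapter \ref{5} we state and prove a second version of the main theorem, for families defined over a number field. The first version is deduced from it in Chapter \ref{6}. Chapter \ref{7} lists some questions which remain.

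\chapter{Dynatomic curves}\label{2}

\section{Families}\label{2.1}

Let $B$ be a smooth irreducible affine curve over $\C$, with smooth compactification $\overline B$ and function field $K$. A {\em family} is a morphism
$$f:B\times\PP\to B\times\PP,\qquad f(t,x)=(t,f_{t}(x)),$$
with every $f_{t}$ of degree $d\geq 2$. We also regard $f$ as a rational map over $K$. It is {\em isotrivial} if the $f_{t}$ are all M\"obius conjugate. We call it {\em bifurcating} if it is neither isotrivial nor a family of flexible Latt\`es maps.

For a preperiodic point $z\in\PP(\overline K)$, let $X_{z}$ be the compact Riemann surface with function field $K(z)$. These are the dynatomic curves. We write
$$D(z)=[K(z):K],\qquad N(z)=\#\{f^{j}(z):j\geq 0\}.$$
Then $D(z)\leq 2d^{N(z)}$, and only finitely many $z$ have a given value of $N(z)$. If $X'\to X$ is a map of degree $e$ between compact Riemann surfaces, then
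\begin{equation}\label{2.1.1}
\gon(X)\leq\gon(X')\leq e\gon(X).
\end{equation}

The letter $C$ denotes a positive constant which may change from line to line. It may depend on $f$, and on choices made once and for all, but not on $z$.

\section{Critical points}\label{2.2}

We use the following facts about a bifurcating family.
\begin{itemize}
\item Some critical point $c\in\PP(\overline K)$ is not preperiodic \cite{Mc1}.
\item Every such $c$ has canonical height $\hat h(c)>0$ \cite{B2}.
\item Every such $c$ in $\PP(K)$ is {\em active}: the maps $t\mapsto f_{t}^{j}(c(t))$ do not form a normal family on $B$, nor on $B$ minus any finite set \cite{DF}.
\end{itemize}

We are free to remove finitely many points from $B$. We may also replace $B$ by a fixed finite cover. This replaces $X_{z}$ by a cover of bounded degree with $O(D(z))$ branch points, which does not affect the theorem in \ref{2.5}. So we assume that the critical points are pairwise disjoint morphisms $B\to\PP$. We also assume that $f$ has a homogeneous lift $F$, whose coefficients are regular on $B$ and whose resultant has no zeros on $B$.

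\section{Green functions}\label{2.3}

In this section, $f$ is a rational map over $K$ or over a number field. The places of $K$ are the points $v$ of $\overline B$, with $|\cdot|_{v}=e^{-{\rm ord}_{v}}$. Let $\C_{v}$ be a completed algebraic closure of the completion at $v$. For $x,y\in\PP(\C_{v})$ with lifts $\tilde x,\tilde y\in\C_{v}^{2}$, put
$$[x,y]_{v}=-\log\frac{|\tilde x\wedge\tilde y|_{v}}{\|\tilde x\|_{v}\|\tilde y\|_{v}},\qquad
G_{v}(\tilde x)=\lim_{j\to\infty}d^{-j}\log\|F^{j}(\tilde x)\|_{v},$$
$$h_{v}(x)=G_{v}(\tilde x)-\log\|\tilde x\|_{v}-\frac{\log|{\rm Res}\,F|_{v}}{2d(d-1)},$$
$$g_{v}(x,y)=[x,y]_{v}+h_{v}(x)+h_{v}(y).$$
The norm is Euclidean at archimedean places, and is the maximum norm at the others. Thus $e^{-[x,y]_{v}}$ is the chordal distance. Angle brackets denote the average over all embeddings into $\C_{v}$, over the ground field, of a finite extension containing the points concerned. Sums over the places of a number field carry the usual weights. For the following properties, see \cite{BR}, and \cite{B1} for the third.
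\begin{itemize}
\item[1.] The function $h_{v}$ is bounded and H\"older. It vanishes for all but finitely many $v$, and in particular for $v\in B$.
\item[2.] If $\mu_{v}$ is the equilibrium measure of $f$, then $\int g_{v}(x,y)\,d\mu_{v}(y)=0$. At a nonarchimedean place, this refers to the extension of $g_{v}$ to the Berkovich line.
\item[3.] For any $s\geq 2$ distinct points, $\sum_{i\neq j}g_{v}(x_{i},x_{j})\geq -Cs\log s$.
\item[4.] For distinct algebraic points, $\sum_{v}\langle g_{v}(x,y)\rangle=\hat h(x)+\hat h(y)$.
\end{itemize}

Let $S$ be a set of $s\geq 2$ preperiodic points, and let $V$ be any set of places. Then
\begin{equation}\label{2.3.1}
\sum_{v\in V}\ \sum_{x\neq y\in S}\langle g_{v}(x,y)\rangle\leq Cs\log s,
\end{equation}
with $C$ independent of $S$ and $V$. For the sum over all places is $0$, by 4, and the sum over the places outside $V$ is at least $-Cs\log s$, by 1 and 3.

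\section{An upper bound on the genus}\label{2.4}

\begin{ulemma}
For every preperiodic $z$, we have $\genus(X_{z})\leq CD(z)\log(2D(z))$.
\end{ulemma}

\begin{proof}
We can assume that $D(z)\geq 2$. Apply (\ref{2.3.1}) to the set of conjugates of $z$ over $K$, with $V=B$. All the terms are nonnegative. A point of $X_{z}$ over $v\in B$, with ramification index $e$, gives $e$ conjugates any two of which satisfy $[x,y]_{v}\geq 1/e$. So it contributes at least $e-1$. The total ramification over $\overline B\setminus B$ is at most $CD(z)$. The Riemann--Hurwitz formula gives the result.
\end{proof}

\section{The Main Theorem (first version)}\label{2.5}

\begin{mainone}
Let $f$ be a bifurcating family over $\C$. There are constants $\kappa>0$ and $C$ such that, for all but finitely many preperiodic $z\in\PP(\overline K)$, the following hold, with $N=N(z)$ and $D=D(z)$.
\begin{itemize}
\item[1.] $e^{\kappa N}\leq D\leq 2d^{N}$.
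\item[2.] $\kappa ND\leq\genus(X_{z})\leq CND$.
\item[3.] $e^{\kappa N}\leq\gon(X_{z})\leq Cd^{N}$.
\end{itemize}
\end{mainone}

The upper bounds follow from \ref{2.1} and \ref{2.4}. Neither of the excluded kinds of family can be admitted. In an isotrivial family, $D$ is bounded. In a flexible Latt\`es family, take the points coming from torsion points of order $p^{j}$, for a fixed odd prime $p$ not dividing $d$. These have $N\geq p^{j}/C$ and $D\leq Cp^{2j}$.

\chapter{The circle action and counting}\label{3}

\section{An inequality of Milnor--Wood type}\label{3.1}

In the following lemma, the point $\infty$ will be the critical value. It matters that the coefficient of $\#S$ is exactly $1$, for every $N$.

\begin{ulemma}
Let $w_{0}=0$, $w_{1}=1$, $w_{2},\dots,w_{N-1}$ be meromorphic functions on a compact Riemann surface $X$, with $N\geq 3$. Suppose that their values are finite and pairwise distinct outside a finite nonempty set $S$. Let $m_{p}\geq 0$ be the largest order of a pole at $p$ of any $w_{j}$. Then
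$$\sum_{p\in S}m_{p}\leq 4\genus(X)+\#S.$$
\end{ulemma}

\begin{proof}
The functions define a monodromy homomorphism from $\pi_{1}(X\setminus S)$ to the braid group. This is the group of isotopy classes of homeomorphisms of an $N$-punctured closed disc which are the identity on the boundary.

Give the punctured disc a hyperbolic metric with cusps and geodesic boundary. Its universal cover is a convex subset of the hyperbolic plane. Choose one boundary line $\Lambda$, and lift each homeomorphism so as to fix $\Lambda$ pointwise. The lifts extend to the circle which bounds the compactified universal cover. So the braid group acts on the open interval complementary to $\overline\Lambda$ in this circle.

The full twist $T$ is central. At ideal points it agrees with a generator of the stabiliser of $\Lambda$ in the covering group, so it has no fixed point in the interval. Identify the interval with $\mathbb R$ so that $T$ is $x\mapsto x+1$. Every braid $b$ then has a translation number $\tau(b)$, which is the twist number of \cite{Mal}. Translation numbers of homeomorphisms commuting with $x\mapsto x+1$ are invariant under conjugacy, and satisfy
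$$\tau(b^{-1})=-\tau(b),\quad \tau(Tb)=\tau(b)+1,\quad |\tau(bb')-\tau(b)-\tau(b')|\leq 1.$$

Let $\zeta$ be a local coordinate centred at $p\in S$. The functions $\zeta^{m_{p}}w_{j}$ are holomorphic at $p$, and take at least two different values there. Their braid $b$ along a small circle round $p$ is supported in disjoint small discs round these values. So $b$ is the identity on an essential arc with both ends on the boundary. It fixes the second endpoint of a lift of this arc starting on $\Lambda$, and hence $\tau(b)=0$. The braid of the $w_{j}$ along the same circle is $T^{-m_{p}}b$, with translation number $-m_{p}$.

The standard relation in $\pi_{1}(X\setminus S)$ writes the identity as a product of $4\genus(X)+\#S$ elements. The translation numbers of the first $4\genus(X)$ cancel in pairs, and those of the others are the numbers $-m_{p}$. Each multiplication introduces an error of at most $1$.
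\end{proof}

\section{The view from the critical value}\label{3.2}

For the rest of this chapter, $f$ is bifurcating and $c$ is a fixed critical point which is not preperiodic. Let $z$ have preperiod $l$ and period $n$, with $N=l+n\geq 3$. Write $X=X_{z}$, $D=D(z)$ and $z_{j}=f^{j}(z)$.

For distinct $x,y\in\PP(K(z))$ and $p\in X$, let $[x,y]_{p}$ be the order of contact at $p$ of the maps $x,y:X\to\PP$. Then
$$\sum_{p\ {\rm over}\ v}[x,y]_{p}=D\langle[x,y]_{v}\rangle,\qquad \sum_{p\in X}[x,y]_{p}=\deg x+\deg y.$$
Preperiodic points have bounded Weil height. So $\deg z_{j}\leq C_{0}D$, where $C_{0}$ depends only on the rational map $f$ over $K$. Fix an integer $n_{0}\geq 16C_{0}/\hat h(c)$. Remove from $B$ the finitely many $t$ for which $c(t)$ is periodic with period less than $n_{0}$.

At each place $v$ of $K$ there is $\lambda_{v}\geq 0$, equal to $0$ for $v\in B$, such that
\begin{equation}\label{3.2.1}
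[f(x),f(y)]_{v}\geq[x,y]_{v}-\lambda_{v},\qquad [f(x),f(c)]_{v}\geq 2[x,c]_{v}-\lambda_{v}.
\end{equation}
This is because $F(\tilde x)\wedge F(\tilde y)$ is divisible by $\tilde x\wedge\tilde y$, and $F(\tilde x)\wedge F(\tilde c)$ by $(\tilde x\wedge\tilde c)^{2}$. We shall count the passages of the orbit through $c$ by means of
$$a_{p}=\max_{j}[z_{j},c]_{p},\qquad A=\sum_{p\in X}a_{p}.$$

\begin{ulemma}
$A\leq 4\genus(X)+CD\log N$.
\end{ulemma}

\begin{proof}
Let $c'=f(c)$ and $b_{p}=\max_{j}[z_{j},c']_{p}$. Let $w_{j}$ be the image of $z_{j}$ under the M\"obius transformation over $K(z)$ which sends $z_{0},z_{1},c'$ to $0,1,\infty$. Let $S$ consist of the points over $\overline B\setminus B$, the points where two of $z_{0},\dots,z_{N-1}$ agree, and the points where $b_{p}>0$. Then \ref{3.1} applies.

For $j\neq 0$ we have
$$-{\rm ord}_{p}(w_{j})=[z_{j},c']_{p}+[z_{0},z_{1}]_{p}-[z_{j},z_{0}]_{p}-[z_{1},c']_{p}.$$
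If $[z_{j},c']_{p}>[z_{0},c']_{p}$, then $[z_{j},z_{0}]_{p}=[z_{0},c']_{p}$. So in all cases
$$m_{p}\geq b_{p}-[z_{0},c']_{p}-[z_{1},c']_{p},$$
and therefore $\sum_{p}b_{p}\leq 4\genus(X)+\#S+CD$.

Suppose that $z_{i}(p)=z_{j}(p)$, with $p$ over $B$ and $i<j<N$. If $n$ divides $j-i$, then $i<l$ and $z_{l-1}(p)=z_{l+n-1}(p)$. Otherwise, $z_{l}(p)=z_{l+n/r}(p)$ for some prime $r$ dividing $n$. So there are at most $2C_{0}D(1+\log_{2}n)$ such points $p$. Hence
$$\#S\leq\#\{p\ {\rm over}\ B:b_{p}>0\}+CD\log N.$$
By (\ref{3.2.1}), if $p$ is over $B$ and $b_{p}>0$, then $b_{p}-1\geq a_{p}$. Also by (\ref{3.2.1}), the sum of $a_{p}-b_{p}$ over the points above $\overline B\setminus B$ is at most $CD$. The lemma follows.
\end{proof}

By property 4 of \ref{2.3}, each $z_{j}$ meets $c$ with total weight $D\hat h(c)$. But $A$ records only one value of $j$ at each $p$. The next two sections control what is lost.

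\section{Places in $B$}\label{3.3}

\begin{ulemma}
$\displaystyle\sum_{p\ {\rm over}\ B}\ \sum_{j<N}[z_{j},c]_{p}\leq\sum_{p\ {\rm over}\ B}a_{p}+\tfrac18ND\hat h(c)$.
\end{ulemma}

\begin{proof}
Let $p$ be over $t\in B$, and suppose that $z_{i}(p)=z_{j}(p)=c(t)$ with $i<j<N$. Then $c(t)$ is periodic, and the cycle in the orbit of $z$ specialises onto the cycle of $c(t)$. The points of this cycle are simple fixed points of $f_{t}^{n}$, so its period is exactly $n$. Thus $n\geq n_{0}$, $n$ divides $j-i$, and $i<l$. By (\ref{3.2.1}),
$$\min([z_{i},c]_{p},[z_{j},c]_{p})\leq[z_{i},z_{j}]_{p}\leq[z_{l-1},z_{l+n-1}]_{p}.$$
So, apart from one largest term, at most $N/n_{0}$ of the terms $[z_{j},c]_{p}$ are nonzero, and each of them is at most $[z_{l-1},z_{l+n-1}]_{p}$. Their sum over all $p$ is at most $2C_{0}DN/n_{0}$.
\end{proof}

\section{Places outside $B$}\label{3.4}

Fix $v\in\overline B\setminus B$. For $M\geq 2$ we write
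$$g_{v}(x,c)=g_{v}^{M}(x,c)+([x,c]_{v}-M)^{+},$$
where $g_{v}^{M}(x,y)=\min([x,y]_{v},M)+h_{v}(x)+h_{v}(y)$. The two parts of the following lemma deal with the two summands.

\begin{ulemma}
{\rm 1.} If $S$ is a set of $s\geq M^{3}$ preperiodic points, then
$$\frac1s\sum_{x\in S}\langle g_{v}^{M}(x,c)\rangle\leq CM^{-1/2}.$$

{\rm 2.} If $x\in\PP(\C_{v})$ is preperiodic and $r\geq 1$, then $\min([x,c]_{v},[f^{r}(x),c]_{v})\leq Cr$.
\end{ulemma}

\begin{proof}
1. For a point $x$ of the Berkovich line, let $1_{x}$ be the indicator function of the segment from the Gauss point to $x$. Then $[x,y]_{v}$ is the inner product of $1_{x}$ and $1_{y}$, with respect to length. By property 2 of \ref{2.3}, $g_{v}(x,y)$ is the inner product of $1_{x}-\int 1_{w}\,d\mu_{v}(w)$ and $1_{y}-\int 1_{w}\,d\mu_{v}(w)$. So $g_{v}$ is a positive semidefinite kernel on the nonclassical points, as in \cite{FRL,BR}.

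Let $x_{M}$ be the point given by the closed ball of radius $e^{-M}$ about $x$. Since $h_{v}$ is H\"older, $g_{v}(x_{M},y_{M})=g_{v}^{M}(x,y)+O(e^{-\alpha M})$ for some $\alpha>0$. For each embedding of $S$, the Cauchy--Schwarz inequality gives
$$\Big(\sum_{x\in S}g_{v}(x_{M},c_{M})\Big)^{2}\leq CM\Big(\sum_{x\neq y\in S}g_{v}(x,y)+CsM+Cs^{2}e^{-\alpha M}\Big).$$
By (\ref{2.3.1}), the average of the right-hand side over the embeddings is at most $CM(s\log s+sM+s^{2}e^{-\alpha M})$. This is at most $Cs^{2}/M$, because $s\geq M^{3}$.

2. Call the minimum $s$. If $s\leq\lambda_{v}r$ for all $x$ and $r$, there is nothing to prove. So suppose that $s>\lambda_{v}r$ in one instance. The ball $\{y:[y,c]_{v}\geq s\}$ contains $x$ and $f^{r}(x)$. For $y$ in this ball, (\ref{3.2.1}) gives
$$[f^{r}(y),f^{r}(c)]_{v}\geq 2s-\lambda_{v}r>s.$$
So $f^{r}$ maps the ball into a ball of smaller radius inside it. By the Schwarz lemma, the orbit of $c$ converges to an attracting cycle. A small punctured neighbourhood of this cycle contains no preperiodic point, and it contains an iterate of $c$, because $c$ is not preperiodic. So some neighbourhood of $c$ contains no preperiodic point. Then $[x,c]_{v}$ is bounded over all preperiodic $x$, and the claim holds in this case too.
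\end{proof}

\section{Degree and genus}\label{3.5}

We can now prove items 1 and 2 of the Main Theorem. Let $J$ be the set of integers $j$ with $0\leq j<N/2$. Call $M\in[2,N]$ {\em admissible} if $\#J\geq M^{3}$, or if $D(z_{j})\geq M^{3}$ for all $j\in J$. For admissible $M$ and $v\notin B$,
$$\sum_{j\in J}\langle g_{v}^{M}(z_{j},c)\rangle\leq CNM^{-1/2}.$$
This is part 1 of \ref{3.4}, applied in the first case to $\{z_{j}:j\in J\}$, and in the second case to the set of conjugates of each $z_{j}$. By part 2, for each embedding in $\C_{v}$, at most $1+CN/M$ of the indices $j$ have $[z_{j},c]_{v}>M$. So
$$\sum_{j\in J}\langle([z_{j},c]_{v}-M)^{+}\rangle\leq\Big(1+\frac{CN}{M}\Big)\frac1D\sum_{p\ {\rm over}\ v}a_{p}.$$
Adding over all places, and using \ref{3.3}, we obtain
$$\tfrac12N\hat h(c)\leq\sum_{j\in J}\sum_{v}\langle g_{v}(z_{j},c)\rangle\leq\tfrac18N\hat h(c)+CNM^{-1/2}+\frac{CN}{M}\cdot\frac AD.$$
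So $A\geq DM/C$ for all sufficiently large admissible $M$. By \ref{3.2} and \ref{2.4},
\begin{equation}\label{3.5.1}
\frac MC\leq\frac{4\genus(X)}{D}+C\log N\leq C\log(2D)+C\log N.
\end{equation}

We use this twice. The value $M=(N/2)^{1/3}$ is admissible. So $\log D(z)\geq N(z)^{1/3}/C$ for every $z$ with $N(z)$ large. This applies to each $z_{j}$ with $j\in J$, since $N(z_{j})>N/2$. Hence $M=N$ is admissible when $N$ is large. With this value, (\ref{3.5.1}) gives
$$\genus(X)\geq ND/C,\qquad \log D\geq N/C,$$
as required. \qed

\chapter{Moving the critical value}\label{4}

\section{The base map}\label{4.1}

Throughout this chapter, $f$ is bifurcating. Choose $b_{0}$ so that $f^{-b_{0}}(c)\subset\PP(\overline K)$ has at least five elements, for every critical point $c$ which is not preperiodic. After removing finitely many points from $B$, these elements remain distinct at every parameter. The local degree of $f_{t}^{b_{0}}$ at each of them is then locally constant in $t$.

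Take a parameter at which some critical point is active. Take a repelling cycle there, of period $q\geq 3$, which avoids the orbits of the critical points that are preperiodic over $K$. By Montel's theorem, at a nearby parameter $t_{0}$ the active critical point lands on the continuation of this cycle. Let $c$ be the last critical point on its orbit under $f_{t_{0}}$. Then $c$ is not preperiodic over $K$. The map $f_{t_{0}}$ is our base map.

Let $p(t)$ be the point of the cycle with $f_{t_{0}}^{b_{1}}(c(t_{0}))=p(t_{0})$, and let $\lambda(t)$ be its multiplier. The Poincar\'e function $\Psi_{t}:\C\to\PP$ is holomorphic in $t$ near $t_{0}$, is locally injective at $0$, and satisfies
$$\Psi_{t}(0)=p(t),\qquad f_{t}^{q}(\Psi_{t}(\xi))=\Psi_{t}(\lambda(t)\xi).$$
It is transcendental. By Nevanlinna's second main theorem, all but at most four values have infinitely many simple preimages under $\Psi_{t_{0}}$. So some $x\in f_{t_{0}}^{-b_{0}}(c(t_{0}))$ has four distinct nonzero simple preimages. We call them $a_{s}$, for $s\in\{0,1,2,*\}$. Note that $x$ is in the Julia set of $f_{t_{0}}$.

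Put $b=b_{0}+b_{1}$. The local degree $m\geq 2$ of $f_{t}^{b}$ at the continuation $x(t)$ is constant near $t_{0}$. So there are charts $\iota_{t}$, holomorphic in $(t,y)$ near $(t_{0},0)$, with $\iota_{t}(0)=x(t)$ and
$$f_{t}^{b}(\iota_{t}(y))=\Psi_{t}(V(t)+y^{m}),\qquad V(t_{0})=0.$$
The function $V$ gives the position of the critical value. It is not identically zero, because $c$ is not preperiodic. We choose the local coordinate $t$ so that $t_{0}=0$ and $V(t)=t^{e}$. Define $\xi_{s}(t,y)$ near $(0,0)$ by
$$\Psi_{t}(\xi_{s}(t,y))=\iota_{t}(y),\qquad \xi_{s}(0,0)=a_{s}.$$
Then $\partial\xi_{s}/\partial y\neq 0$. For a positive integer $L$, write $\ell=b+qL$. We have
\begin{equation}\label{4.1.1}
(y')^{m}=\lambda(t)^{-L}\xi_{s}(t,y)-t^{e}\quad\Longrightarrow\quad f_{t}^{\ell}(\iota_{t}(y'))=\iota_{t}(y).
\end{equation}

\section{Parameter space seen in the dynamical plane}\label{4.2}

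From now on $L$ is large. Constants $C$ are independent of $L$, and of the integer $k$ introduced below. Fix a Jordan domain $Z$ containing the four points $a_{s}$, with compact closure in $\C\setminus\{0\}$. Choose $\epsilon$ with $\epsilon^{m}=\lambda(0)^{-L}$, and a branch
$$t(\zeta)=(\epsilon^{m}\zeta)^{1/e},\qquad \zeta\in Z.$$
Thus the new parameter $\zeta$ is the critical value, magnified. The equation in (\ref{4.1.1}) becomes
$$(y')^{m}=\epsilon^{m}\Phi_{s}(\zeta,y),\qquad \Phi_{s}(\zeta,y)=\Big(\frac{\lambda(0)}{\lambda(t(\zeta))}\Big)^{L}\xi_{s}(t(\zeta),y)-\zeta.$$
Since $t(\zeta)$ is exponentially small in $L$, the function $\Phi_{s}$ tends uniformly to $\xi_{s}(0,y)-\zeta$ as $L\to\infty$.

We make three choices, in the following order, all independent of $L$.
\begin{itemize}
\item For $s\neq *$, the $m$'th roots of the numbers $a_{s'}-a_{s}$, for $s'\neq s$, are $3m$ distinct points. Surround them by disjoint closed discs of equal radius. These are the {\em discs of type $(s,s')$}.
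\item Choose $\delta>0$ so that the four discs $D_{s}=\{|\zeta-a_{s}|\leq\delta\}$ are disjoint and contained in $Z$. We also require that every $y$ with $|y^{m}-(a_{s'}-a_{s})|\leq 2\delta$ lies in a disc of type $(s,s')$.
\item Choose a disc $W$ centred at $0$, with closure in the domain of the charts, so that for large $L$ and all $s$,
\begin{equation}\label{4.2.1}
|\Phi_{s}(\zeta,y)-(a_{s}-\zeta)|<\delta/4\quad{\rm on}\ Z\times W.
\end{equation}
\end{itemize}

By Rouch\'e's theorem, $\Phi_{s}(\cdot,y)$ has just one zero $\theta_{s}(y)$ in $Z$. It is simple, and within $\delta/4$ of $a_{s}$. As $L\to\infty$, $\theta_{s}$ tends to $\xi_{s}(0,\cdot)$, and so is univalent on a fixed neighbourhood of $0$. Let $\Omega$ be obtained from $Z$ by removing the disc $\{|\zeta-a_{*}|\leq\delta/4\}$, and the sets $\theta_{s}(\epsilon Q)$ for all discs $Q$ of all types $(s,s')$.

For $k\geq 1$, put $s(1)=*$, and $s(i)=i\bmod 3$ for $2\leq i\leq k$. Let $\mathcal Y_{k}$ be the set of $(\zeta,y_{0},\dots,y_{k})$ such that
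$$\zeta\in\Omega,\qquad y_{0}\in W,\qquad y_{i}^{m}=\epsilon^{m}\Phi_{s(i)}(\zeta,y_{i-1})\quad(1\leq i\leq k).$$
For large $L$, all the $y_{i}$ are automatically in $W$.

\begin{ulemma}
The map $\pi:\mathcal Y_{k}\to\Omega\times W$ given by $(\zeta,y_{0})$ is an unbranched covering of degree $m^{k}$.
\end{ulemma}

\begin{proof}
We need to see that no right-hand side vanishes. For $i=1$, this follows from (\ref{4.2.1}). Suppose that $\Phi_{s}(\zeta,y_{i-1})=0$, with $i\geq 2$ and $s=s(i)$. Then $\zeta=\theta_{s}(y_{i-1})\in D_{s}$. Put $s'=s(i-1)$, so that $s'\neq s$. By (\ref{4.2.1}), $(y_{i-1}/\epsilon)^{m}$ is within $2\delta$ of $a_{s'}-a_{s}$. So $y_{i-1}\in\epsilon Q$ for a disc $Q$ of type $(s,s')$, and $\zeta\notin\Omega$.
\end{proof}

Since $W$ is simply connected, we can write $\mathcal Y_{k}=\Omega_{k}\times W$, for a covering $\Omega_{k}\to\Omega$ of degree $m^{k}$.

\section{Symbolic dynamics and four loops}\label{4.3}

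Fix a closed round disc $\Delta\subset Z$, disjoint from the $D_{s}$, with centre $\zeta_{0}$. Fix smooth arcs $\beta_{s}$ in $Z$ from $\zeta_{0}$ to $\partial D_{s}$, which are otherwise disjoint from each other and from all four discs $D_{s}$. Let $\Theta_{s}$ be the union of the four arcs and the three discs $D_{s'}$ with $s'\neq s$. This set is contractible, so we can fix a branch $r_{s}$ of $(a_{s}-\zeta)^{1/m}$ on it.

At a point of $\mathcal Y_{k}$ with $\zeta\in\Theta_{s}$, where $s=s(i)$, define the letter $u_{i}\in\mathbb Z/m$ by
$$y_{i}=\epsilon\,e^{2\pi\sqrt{-1}\,u_{i}/m}\,r_{s}(\zeta)\Big(\frac{\Phi_{s}(\zeta,y_{i-1})}{a_{s}-\zeta}\Big)^{1/m}.$$
The last root is the principal one, which makes sense by (\ref{4.2.1}). Along a path in $\mathcal Y_{k}$, the letter $u_{i}$ is constant while $\zeta$ stays in $\Theta_{s(i)}$. The points of $\Omega_{k}$ over $\zeta_{0}$ are now labelled by the words $u\in(\mathbb Z/m)^{k}$.

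Suppose that $\zeta\in D_{s}$, with $s\neq *$, and that $s'=s(i)\neq s$. Then $y_{i}/\epsilon$ lies in a disc of type $(s,s')$. By connectedness, this disc depends only on $s$, $s'$ and $u_{i}$. Call it $Q(s,s',u_{i})$. By rotational symmetry, different letters give different discs.

Let $\omega_{s}'$ be a loop in $D_{s}\cap\Omega$, based at the end of $\beta_{s}$, chosen as follows. For $s=*$, it goes once anticlockwise round $\partial D_{*}$. For $s\neq *$, it has winding number $j$ round $\theta_{s}(\epsilon Q(s,s',j))$, for all $s'\neq s$ and $0\leq j<m$. Put
$$\omega_{s}=\beta_{s}*\omega_{s}'*\overline{\beta_{s}},$$
where the bar denotes the reverse path.

\begin{ulemma}
The monodromy $E_{s}$ of $\Omega_{k}$ along $\omega_{s}$ is as follows. The map $E_{*}$ adds $1$ to $u_{1}$. For $s\in\{0,1,2\}$, the map $E_{s}$ adds $u_{i-1}$ to $u_{i}$, for every $i\geq 2$ with $i\equiv s\bmod 3$. All other letters are unchanged.
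\end{ulemma}

\begin{proof}
If $s(i)\neq s$, then $\omega_{s}$ stays in $\Theta_{s(i)}$, so $u_{i}$ is unchanged. Along $\omega_{*}'$, the function $\Phi_{*}(\zeta,y_{0})$ winds once round $0$. This gives the claim for $E_{*}$.

Now let $s(i)=s\neq *$. While $\zeta$ runs along $\omega_{s}'$, the coordinate $y_{i-1}$ stays in $\epsilon Q$, for $Q=Q(s,s(i-1),u_{i-1})$. Close up the path $(\zeta,y_{i-1})$ by moving $y_{i-1}$ back inside $\epsilon Q$, with $\zeta$ fixed on $\partial D_{s}$. By (\ref{4.2.1}), the change in $u_{i}$ is the winding number of $\Phi_{s}$ along the resulting loop. The function $\Phi_{s}$ has no zeros on $\Omega\times\epsilon Q$. So we can contract the second coordinate of the loop to a point $y\in\epsilon Q$. The winding number is then that of $\omega_{s}'$ round the simple zero $\theta_{s}(y)$, which is $u_{i-1}$ modulo $m$.
\end{proof}

\section{Expansion}\label{4.4}

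\begin{ulemma}
There is $C$, depending only on $m$, such that for every $k$, and every function $\varphi$ of mean zero on $(\mathbb Z/m)^{k}$,
$$\|\varphi\|_{2}^{2}\leq C\sum_{s}\|\varphi\circ E_{s}-\varphi\|_{2}^{2}.$$
\end{ulemma}

\begin{proof}
Suppose that $\|\varphi\|_{2}=1$, and that all four differences have norm at most $\eta\leq 1$. The squared moduli of the Fourier coefficients of $\varphi$ define a probability measure $P$ on the nonzero vectors $\xi\in(\mathbb Z/m)^{k}$. Using $E_{*}$, we have $P(\xi_{1}\neq 0)=O(\eta)$. For $s\neq *$, the transpose $E_{s}^{T}$ adds $\xi_{i}$ to $\xi_{i-1}$, for $i\geq 2$ with $i\equiv s$. It changes the measure of any set by at most $2\eta$.

Put $\xi_{i}=0$ for $i>k$, and let $i(\xi)$ be the least index with $\xi_{i}\neq 0$. Let $A_{j}$ be the set of nonzero $\xi$ for which the $j$ coordinates starting from $i(\xi)$ are equal. Let $A_{j}^{s}$ be the subset on which $i(\xi)\geq 2$ and $i(\xi)\equiv s\bmod 3$.

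For $j=1,2$, the map $E_{s}^{T}$ sends $A_{j}^{s}$ into $A_{j+1}$, and lowers $i(\xi)$ by one. So the images for the three values of $s$ are disjoint. Since $P(A_{1})=1$, it follows that $P(A_{2})$ and $P(A_{3})$ are both $1-O(\eta)$.

On the other hand, let $\xi\in A_{3}^{s}$ and $i=i(\xi)$. The map $E_{s+2}^{T}$ leaves $i(\xi)$ and $\xi_{i}$ unchanged, and replaces $\xi_{i+1}$ by $2\xi_{i}\neq\xi_{i}$. So the three sets $E_{s+2}^{T}(A_{3}^{s})$ are disjoint from each other and from $A_{2}$. Hence $P(A_{2})=O(\eta)$. So $\eta$ is bounded below in terms of $m$.
\end{proof}

\section{A Poincar\'e inequality}\label{4.5}

Let $\Delta_{k}\subset\Omega_{k}$ be the preimage of $\Delta$. Let $dA$ be the area measure on $\Delta$, normalised to have mass $1$. We use the same symbol for its pullbacks, so that $\Delta_{k}$ has area $m^{k}$. Recall that the Dirichlet integral on a Riemann surface does not depend on a choice of conformal metric.

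\begin{ulemma}
There is a compact set $\Omega'\subset\Omega$, independent of $k$, whose preimage $\Omega_{k}'$ has the following property. If $\varphi\in W^{1,2}_{\rm loc}(\Omega_{k})$ is real, and vanishes on at least half the area of $\Delta_{k}$, then
$$\int_{\Delta_{k}}\varphi^{2}\,dA\leq CL^{2}\int_{\Omega_{k}'}|\nabla\varphi|^{2}.$$
\end{ulemma}

\begin{proof}
In the coordinate $(\zeta-\theta_{s}(0))/(\epsilon\theta_{s}'(0))$, the sets $\theta_{s}(\epsilon Q)$ converge to the discs $Q$ as $L\to\infty$. So for $s\neq *$ we can take $\omega_{s}'$ as follows. It runs radially towards $\theta_{s}(0)$ until it is at distance $C|\epsilon|$, then along a circular arc, then round a loop which is fixed in the rescaled coordinate, and then returns the way it came.

Since $\log(1/|\epsilon|)\leq CL$, each $\omega_{s}$ can be followed by a chain of at most $CL$ closed round discs in $\Omega$, starting and ending with $\Delta$, in which consecutive discs overlap in a definite proportion of the area of each. Let $\Omega'$ be the union of the four chains.

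Let $\bar\varphi(u)$ be the mean of $\varphi$ on the lift of $\Delta$ labelled $u$. By the Poincar\'e inequality for a disc, the squared difference between the means on two consecutive lifted discs is at most $C$ times the Dirichlet integral over their union. Add along the lifted chain from $u$ to $E_{s}u$, using the Cauchy--Schwarz inequality, and then add over $u$. The lifts of any one disc are disjoint, so
$$\sum_{u}|\bar\varphi(E_{s}u)-\bar\varphi(u)|^{2}\leq CL^{2}\int_{\Omega_{k}'}|\nabla\varphi|^{2}.$$
Let $\varphi_{0}$ be the mean of $\varphi$ on $\Delta_{k}$. By \ref{4.4}, and the Poincar\'e inequality on each lift of $\Delta$, the same bound holds for $\int_{\Delta_{k}}(\varphi-\varphi_{0})^{2}dA$. This integral is at least $\frac12m^{k}\varphi_{0}^{2}$, by the vanishing assumption. The lemma follows.
\end{proof}

\chapter{The number field case}\label{5}

\section{The Main Theorem (second version)}\label{5.1}

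In this chapter, $B$ and $f$ are defined over a number field $K_{0}\subset\C$. Topologically stable parameters are open and dense in $B$ \cite{MS}. So we can fix an algebraic parameter $t_{1}$ such that all nearby maps are topologically conjugate to $f_{t_{1}}$. We enlarge $K_{0}$ so that $t_{1}\in B(K_{0})$. The number of distinct solutions of $f_{t}^{i}(x)=f_{t}^{j}(x)$ is constant near $t_{1}$, for all $i\neq j$. So distinct preperiodic points of $f$ remain distinct at $t_{1}$.

For a preperiodic point $z$, let $Y\subset B\times\PP$ be the union of the curve traced out by $z$ and all its Galois conjugates over $K_{0}$. Let $D^{*}=D^{*}(z)\geq D(z)$ be the degree of $Y$ over $B$. All the components of $Y$ have the same gonality.

\begin{maintwo}
Let $f$ be a bifurcating family defined over a number field. There are $\kappa>0$ and $C$ such that, for every preperiodic $z$,
$$\gon(X_{z})\geq D^{*}(z)^{\kappa}/C.$$
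\end{maintwo}

We can assume that $D^{*}$ is large. The idea is that $Y$ is so well distributed that it contains approximate copies of the surface $\Omega_{k}$, with $k$ proportional to $\log D^{*}$.

\section{Equidistribution}\label{5.2}

Write $G_{t}$, $h_{t}$, $g_{t}$ and $\mu_{t}$ for the objects of \ref{2.3} attached to the complex map $f_{t}$. The function $G_{t}(\tilde x)$ is plurisubharmonic and locally H\"older in both variables together. It is a local potential for the Green current $T$ on $B\times\PP$. This current satisfies $f^{*}T=d\cdot T$, and its slices are the measures $\mu_{t}$. We normalise $dd^{c}$ so that $dd^{c}\log|x|=\delta_{0}$. Put
$$U(t,x)=\frac1{D^{*}}\sum_{y\in Y_{t}}g_{t}(x,y),$$
where $Y_{t}$ is the fibre of $Y$, counted with multiplicity.

If $\tilde y$ is a local holomorphic lift of a preperiodic point, then $F^{l+n}(\tilde y)$ is a nonvanishing multiple of $F^{l}(\tilde y)$. So $G_{t}(\tilde y)$ is harmonic. Hence
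\begin{equation}\label{5.2.1}
dd^{c}U=T-[Y]/D^{*}.
\end{equation}

\begin{ulemma}
For each compact $B_{0}\subset B$, we have $\|U\|_{L^{1}(B_{0}\times\PP)}\leq C(\log D^{*}/D^{*})^{1/2}$.
\end{ulemma}

\begin{proof}
Write $D$ for $D^{*}$ in this proof, and let $y_{1},\dots,y_{D}$ be the points of $Y_{t}$. The function
$$E(t)=D^{-2}\sum_{i\neq j}g_{t}(y_{i},y_{j})$$
is harmonic where the $y_{i}$ are distinct, and tends to $+\infty$ where two of them meet. So it is superharmonic on $B$. By (\ref{2.3.1}) for the map $f_{t_{1}}$ over $K_{0}$, we have $E(t_{1})\leq C\log D/D$.

Fix a relatively compact domain in $B$ containing $B_{0}$ and $t_{1}$. We claim that, for $t$ in this domain,
\begin{equation}\label{5.2.2}
\|U(t,\cdot)\|_{L^{1}}^{2}\leq C\big(E(t)+C\log D/D\big).
\end{equation}
Let $\omega$ be normalised spherical area, so that $\mu_{t}=\omega+dd^{c}h_{t}$. Let $\alpha<1$ be a H\"older exponent for the functions $h_{t}$. Let $\nu$ be the average of the uniform probability measures on the circles of radius $\rho=D^{-1/\alpha}$ about the $y_{i}$. Since $dd^{c}[\cdot,y]\leq\omega$, averaging over these circles increases $[y_{i},y_{j}]$ by at most $C\rho^{2}$. It changes $h_{t}$ by at most $C\rho^{\alpha}$. Each of the $D$ diagonal terms is at most $\log(1/\rho)+C$. So
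$$I:=\iint g_{t}\,d\nu\,d\nu\leq E(t)+C\log D/D.$$

The function $U'=\int g_{t}(\cdot,y)\,d\nu(y)$ satisfies $dd^{c}U'=\mu_{t}-\nu$ and $\int U'd\mu_{t}=0$. So $\int dU'\wedge d^{c}U'=I$. Also $\int dh_{t}\wedge d^{c}h_{t}\leq 2\sup|h_{t}|$, and therefore
$$\Big|\int U'\,\omega\Big|=\Big|\int dU'\wedge d^{c}h_{t}\Big|\leq C\sqrt I.$$
The Poincar\'e inequality on the sphere now gives $\|U'\|_{L^{1}}\leq C\sqrt I$. The map $y\mapsto g_{t}(\cdot,y)$ is $\alpha$-H\"older into $L^{1}$, so $\|U(t,\cdot)-U'\|_{L^{1}}\leq C/D$. This proves (\ref{5.2.2}).

The right-hand side of (\ref{5.2.2}) is thus a nonnegative superharmonic function on the domain. By the mean value inequality along chains of discs, its integral over $B_{0}$ is at most a constant times its value at $t_{1}$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{The part of $Y$ which follows the model}\label{5.3}

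We return to the notation of Chapter \ref{4}, and write $w=y_{0}$. Define
$$j(\zeta,w)=(t(\zeta),\iota_{t(\zeta)}(w)),\qquad j_{k}(\zeta,y_{0},\dots,y_{k})=j(\zeta,y_{k}).$$
By (\ref{4.1.1}), $\zeta$ and $y_{k}$ determine all the $y_{i}$. So $j_{k}$ is an open embedding of $\mathcal Y_{k}=\Omega_{k}\times W$ in $B\times\PP$, and $f^{\ell k}\circ j_{k}=j\circ\pi$. Put $H=D^{*}m^{k}d^{-\ell k}$. By (\ref{5.2.1}),
\begin{equation}\label{5.3.1}
H^{-1}\pi_{*}j_{k}^{*}[Y]=j^{*}T-m^{-k}d^{\ell k}\,dd^{c}\pi_{*}(U\circ j_{k}).
\end{equation}

Let $\Lambda\geq 1$ bound the spherical derivatives of the maps $f_{t}$, for $t$ near $t_{0}$. By a change of variables, the $L^{1}$ norm of $\pi_{*}(U\circ j_{k})$ is at most $\Lambda^{2\ell k}$ times the norm in \ref{5.2}, up to a factor depending only on $L$. We take $k$ to be the largest integer with
\begin{equation}\label{5.3.2}
(d\Lambda^{2})^{\ell k}\leq(D^{*})^{1/4}.
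\end{equation}
Then, for fixed $L$, the left-hand side of (\ref{5.3.1}) converges weakly to $j^{*}T$ as $D^{*}\to\infty$.

Fix a smooth function $\chi:W\to[0,1]$ with compact support, equal to $1$ near $0$. We regard it as a function of $w$ on $\mathcal Y_{k}$. Define three measures on the normalisation of $j_{k}^{-1}(Y)$:
$$\nu=\chi^{2}\,dA,\qquad \nu'=1_{\supp\chi}\,dA,\qquad \nu''=1_{\zeta\in\Omega'}\,|\nabla\chi|^{2}.$$
The first two are supported over $\Delta$. The third is the Dirichlet integrand of the restriction of $\chi$ to the curve. It measures the extent to which sheets of $Y$ leave the model as $\zeta$ moves.

\begin{ulemma}
There are $C$ and $\vartheta<1$, independent of $L$, such that the following holds when $L$ is large, and $D^{*}$ is large in terms of $L$. The total mass of $\nu$ is at least $H/C$, that of $\nu'$ is at most $2H$, and that of $\nu''$ is at most $C\vartheta^{L}H$.
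\end{ulemma}

\begin{proof}
By the weak convergence, it is enough to estimate the corresponding masses for $j^{*}T$. The measure $j^{*}T\wedge dA$ is the average over $\zeta\in\Delta$ of the measures $\iota_{t(\zeta)}^{*}\mu_{t(\zeta)}$. Its mass is at most $1$. As $L\to\infty$, its integral against $\chi^{2}$ tends to $\int\chi^{2}\,\iota_{0}^{*}\mu_{0}$. This is positive, because $\iota_{0}(0)$ is in the Julia set.

The measure $\nu''$ is at most $C$ times the pullback of area in the $w$-plane, restricted to the compact set $\Omega'\times\supp\chi$. So we need to bound the mass of $j^{*}T$ on each slice $\Omega\times\{w\}$. In the coordinate $t$, this slice lies in a disc of radius $r=C|\lambda(0)|^{-L/e}$. The potential of $T$ is uniformly $\alpha$-H\"older in $(t,w)$. By Jensen's formula on the disc of radius $2r$, the mass is at most $Cr^{\alpha}$. So we can take $\vartheta=|\lambda(0)|^{-\alpha/e}$.
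\end{proof}

\section{Proof of the second version}\label{5.4}

We need a decomposition theorem of Grigor'yan, Netrusov and Yau \cite{GNY}, which we state for the round sphere. An {\em annulus} is a set $R=\{r\leq{\rm dist}(\cdot,x)<r'\}$ with $0\leq r<r'$, and $2R$ denotes $\{r/2\leq{\rm dist}(\cdot,x)<2r'\}$.

\begin{utheorem}
There is an absolute constant $c_{0}>0$ with the following property. For every finite nonatomic measure on the sphere, and every integer $Q\geq 1$, there are $Q$ annuli $R_{i}$, each carrying at least the proportion $c_{0}/Q$ of the total mass, such that the sets $2R_{i}$ are disjoint.
\end{utheorem}

For each annulus $R$, there is a Lipschitz function with values in $[0,1]$ which is $1$ on $R$, is $0$ outside $2R$, and has Dirichlet integral bounded by an absolute constant. It can be taken to be piecewise linear in the distance to the centre.

Put $\eta=\nu'+\vartheta^{-L}\nu''$. By \ref{5.3}, some component of $Y$, with compact model $X$, satisfies
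\begin{equation}\label{5.4.1}
0<\eta(X)\leq C\nu(X).
\end{equation}
Here the measures are transferred by $j_{k}$, and extended by zero to the rest of $X$.

Let $\psi:X\to[0,1]$ be Lipschitz, with $\eta(\psi>0)\leq m^{k}/2$. We claim that
\begin{equation}\label{5.4.2}
\nu(\psi=1)\leq CL^{2}\Big(\int_{X}|\nabla\psi|^{2}+\vartheta^{L}\eta(\psi>0)\Big).
\end{equation}
To see this, define $\varphi\geq 0$ on $\Omega_{k}$ by
$$\varphi^{2}=\sum(\psi\chi)^{2},$$
where the sum is over the points of $X$ in $\Omega_{k}\times W$ above the given point, with multiplicity. Since $\chi$ has compact support, $\varphi$ is continuous, and it is locally Lipschitz outside a finite set. Almost everywhere, $|\nabla\varphi|^{2}\leq\sum|\nabla(\psi\chi)|^{2}$. So $\varphi\in W^{1,2}_{\rm loc}$, and
$$\int_{\Omega_{k}'}|\nabla\varphi|^{2}\leq 2\int_{X}|\nabla\psi|^{2}+2\nu''(\psi>0).$$
The subset of $\Delta_{k}$ on which $\varphi\neq 0$ has area at most $\nu'(\psi>0)\leq m^{k}/2$. Also $\int_{\Delta_{k}}\varphi^{2}dA\geq\nu(\psi=1)$. So (\ref{5.4.2}) follows from \ref{4.5}.

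The constants in (\ref{5.4.1}) and (\ref{5.4.2}) do not depend on $L$. We now fix $L$ so that $L^{2}\vartheta^{L}$ is small enough, in terms of these constants and $c_{0}$, for the two steps which follow. First, $\eta(X)>m^{k}/2$. For otherwise we could take $\psi=1$ in (\ref{5.4.2}), contradicting (\ref{5.4.1}). So the integer $Q=\lceil 2\eta(X)/m^{k}\rceil$ satisfies
$$m^{k}/4\leq\eta(X)/Q\leq m^{k}/2.$$

Second, let $\phi:X\to\PP$ have degree $\gon(X)$. Apply the theorem above to $\phi_{*}\nu$ and $Q$. At least one of the annuli $R$ has $\eta(\phi^{-1}(2R))\leq\eta(X)/Q$. Let $\psi$ be the composition of $\phi$ with the cut-off function of $R$. Then
$$\eta(\psi>0)\leq m^{k}/2,\qquad \nu(\psi=1)\geq c_{0}\nu(X)/Q\geq m^{k}/C,\qquad \int_{X}|\nabla\psi|^{2}\leq C\gon(X).$$
In (\ref{5.4.2}), the last term is absorbed by the left-hand side, by the choice of $L$. We are left with
$$m^{k}\leq CL^{2}\gon(X).$$
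By (\ref{5.3.2}), $m^{k+1}\geq(D^{*})^{\kappa}$, for $\kappa=\log m/(4\ell\log(d\Lambda^{2}))$. Since $\gon(X)=\gon(X_{z})$, the proof is complete. \qed

\chapter{The general case}\label{6}

\section{Derivation of the first version from the second}\label{6.1}

For a family defined over a number field, item 3 of \ref{2.5} follows from \ref{5.1} and \ref{3.5}. Now let $f$ be any bifurcating family over $\C$. We shall specialise it to a family over $\Qbar$, so that gonality does not increase and orbit lengths hardly decrease.

The curve $B$, the map $f$ and its critical points are defined over a finitely generated extension of $\Qbar$. So they form the fibre, over a generic point $s_{0}\in S(\C)$, of a family over a smooth affine variety $S$ defined over $\Qbar$. We write $\mathcal B\to S$ for the family of base curves, which we can take to be smooth, with geometrically irreducible fibres. After shrinking $\mathcal B$ and $S$, the critical points are disjoint over $\mathcal B$, and so are the distinct points in the orbit of each preperiodic critical point.

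Every other critical point is active. By Montel's theorem, it lands on a repelling cycle at some parameter of $B$, and not persistently. By Hurwitz's theorem, the same is true in every fibre near $s_{0}$. So it is not preperiodic in such a fibre. Choose $s_{1}\in S(\Qbar)$ close to $s_{0}$ in the complex topology, and let $(B',f')$ be the fibre. Then $f'$ is bifurcating, and is defined over a number field. Its periodic critical points are exactly the specialisations of those of $f$.

Choose a valuation ring $R$ of $\C$ which dominates the local ring of $S$ at $s_{1}$, and has residue field $\Qbar$. Then choose a valuation ring of $\overline K$ which dominates the local ring of $\mathcal B_{R}$ at the generic point of $B'$, and has residue field algebraic over $\Qbar(B')$. The map $f$ has good reduction $f'$. A preperiodic point $z$ of $f$ reduces to a preperiodic point $z'$ of $f'$.

\begin{ulemma}
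$\gon(X_{z'})\leq\gon(X_{z})$ and $N(z')\geq N(z)-C$.
\end{ulemma}

\begin{proof}
Let $\phi\in K(z)$ have degree $\gon(X_{z})$. The residue field of $K(z)$ contains $\Qbar(B')(z')$, and has degree at most $\gon(X_{z})$ over the residue field of $\C(\phi)$. So the latter is transcendental over $\Qbar$. The ruled residue theorem \cite{Oh} says that a non-algebraic residue extension of a simple transcendental extension is itself simple transcendental over a finite extension. Since $\Qbar$ is algebraically closed, the residue field of $\C(\phi)$ is a rational function field over $\Qbar$. The first inequality now follows from (\ref{2.1.1}).

Let $z$ have preperiod $l$ and period $n$, and write $z_{j}=f^{j}(z)$. Suppose that the period drops under reduction. Then the reduced cycle consists of multiple fixed points of $(f')^{n}$, and so it is parabolic. The map $f'$ has only finitely many parabolic cycles. In characteristic zero, the multiplicity of a given point as a fixed point of an iterate is bounded independently of the iterate. So only finitely many periodic points of $f$ reduce to parabolic points, and $n\leq C$.

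We claim that the preperiod never drops. If it does, then $z_{l-1}$ and $z_{l+n-1}$ have the same reduction. They are distinct, and have the same image. So their reduction is a periodic critical point $c'$ of $f'$. This is the reduction of a periodic critical point $c$ of $f$, with the same local degree. Since $c'$ is a simple fixed point of every iterate which fixes it, $z_{l+n-1}=c$. But then $c$, counted with multiplicity, accounts for all the preimages of $z_{l}$ which reduce to $c'$. So $z_{l-1}=c$, which is a contradiction.
\end{proof}

Item 3 of \ref{2.5} for $f$ now follows from item 3 for $f'$. This completes the proof of the Main Theorem. \qed

\section{Two consequences}\label{6.2}

\begin{ucorollary}
Let $f$ be a bifurcating family.
\begin{itemize}
\item[1.] Let $K'$ be a finite extension of $K$, which is the function field of a curve of gonality $\gamma$. Then every preperiodic point in $\PP(K')$ has a forward orbit of at most $C\log(2\gamma)$ elements, where $C$ depends only on $f$.
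\item[2.] Suppose that $f$ is defined over a number field, and that $N(z)$ is large. Over any number field over which $X_{z}$ is defined, it has only finitely many points of degree less than $\frac12e^{\kappa N(z)}$.
\end{itemize}
\end{ucorollary}

\begin{proof}
If $z\in\PP(K')$, then $\gon(X_{z})\leq\gamma$, by (\ref{2.1.1}). This gives 1. By Frey's theorem \cite{Fr}, a curve over a number field with infinitely many points of degree at most $r$ has gonality at most $2r$. This gives 2.
\end{proof}

The logarithm in 1 cannot be replaced by a function of slower growth, in any family. This is seen by taking $K'=K(z)$, and using the upper bound in item 3 of \ref{2.5}.

\chapter{Open Questions}\label{7}

\section{The exponent}\label{7.1}

The exponent $\kappa$ produced by the proof is small, because the words of Chapter \ref{4} describe a very thin subset of the Julia set. We have not determined its best value.

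\medskip

{\em Question 1.} In every bifurcating family, does the largest gonality of a dynatomic curve of period $n$ grow like $d^{\,n-o(n)}$?

\section{Varying the family}\label{7.2}

Our constants depend on the family. So the theorem says nothing about the curves $V_{n}$ of quadratic rational maps with a critical point of period $n$, where the parameter curve itself changes with $n$. A positive answer to the following would give exponential gonality for every component of $V_{n}$.

\medskip

{\em Question 2.} Can the constant in item 1 of \ref{6.2} be chosen to depend only on $d$?

\medskip

The qualitative results of \cite{JX} extend to families of endomorphisms of higher-dimensional projective spaces. The circle action of Chapter \ref{3} has no evident analogue there.

\medskip

{\em Question 3.} In such a family, with nonempty bifurcation set, is the gonality exponential in the orbit length along generic sequences of dynatomic curves?

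\backmatter

\end{document}
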